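\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{remark}
\newtheorem*{remark*}{Remark}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\K}{\mathbb K}
\newcommand{\E}{\mathbb E}
\newcommand{\BP}{\mathbb P}
\newcommand{\D}{\mathbf D}
\newcommand{\bu}{\mathbf u}
\newcommand{\bv}{\mathbf v}
\newcommand{\bz}{\mathbf z}
\newcommand{\bP}{\mathbf P}
\newcommand{\CA}{\mathcal A}
\newcommand{\CO}{\mathcal O}
\newcommand{\CR}{\mathcal R}
\newcommand{\CT}{\mathcal T}
\newcommand{\CU}{\mathcal U}
\newcommand{\CY}{\mathcal Y}
\newcommand{\CZ}{\mathcal Z}
\newcommand{\eps}{\varepsilon}
\newcommand{\db}{\bar\partial}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\tr}{tr}
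\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Dist}{Dist}
\DeclareMathOperator{\re}{Re}

\begin{document}
\title{Universality of eigenvector correlations\\ in non-Hermitian random matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Crawford and Rosenthal, extending work of Chalker and Mehlig, found the large $N$ limits of the eigenvector correlation functions of all orders in the complex Ginibre ensemble. We prove that these limits are universal. They are the same for every real or complex matrix with independent, centered entries of equal variance, bounded density and finite moments. The error is $N^{-1+o(1)}$, also when the eigenvalues are confined to discs whose radius is an arbitrary negative power of $N$. An example shows that the bound on the density cannot be omitted. The proof rests on integration by parts along vector fields which are tangent to the singular sets of the resolvents.
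\end{abstract}

\section{Introduction}

Let $\K$ be $\R$ or $\C$. For $N\in\mathbb N$, consider the matrix $M=M_N=N^{-1/2}(\chi_{ij})_{i,j=1}^N$, where the $\chi_{ij}$ are independent $\K$-valued random variables such that
\begin{equation}\label{H}\tag{H}
\begin{gathered}
\E\chi_{ij}=0,\qquad \E|\chi_{ij}|^2=1,\qquad \E|\chi_{ij}|^p\le\mu_p\quad\text{for all }p\ge3,\\
\chi_{ij}\text{ has a density on $\K$ which is bounded by }\mu_0.
\end{gathered}
\end{equation}
The constants $\mu_0,\mu_3,\mu_4,\dots$ do not depend on $i,j,N$. The entries need not have a common law, and nothing is assumed about $\E\chi_{ij}^2$ in the complex case. Standard Gaussian entries give the real and complex Ginibre ensembles.

Almost surely the eigenvalues $(\lambda_i)_{i=1}^N$ are simple. Let $\mathbf r_i$ and $\mathbf l_i$ be right and left eigenvectors with $\mathbf l_i\cdot\mathbf r_j=\delta_{ij}$, and let $Q_i=\mathbf r_i\mathbf l_i$. The geometry of the eigenbasis is described by the traces $\Tr(Q_{i_1}^\dagger Q_{j_1}\cdots Q_{i_\ell}^\dagger Q_{j_\ell})$. Averaging them, with the $2\ell$ eigenvalues held near prescribed points of the unit disc $\D_1$, gives the eigenvector correlation functions $\rho_{2\ell}$. In the complex Ginibre ensemble, Chalker and Mehlig \cite{CM} found
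\begin{equation}\label{eq:CM}
\rho_2(u,v)=-\frac{1-\bar uv}{|u-v|^4}\,.
\end{equation}
For the same ensemble, Crawford and Rosenthal \cite{CR} proved that the limits of all orders exist and are combinations of products of $\rho_2$ with rational coefficients. For instance,
\begin{equation}\label{eq:rho4}
\rho_4(u_1,v_1,u_2,v_2)=\frac{\rho_2(u_1,v_1)\rho_2(u_2,v_2)-\rho_2(u_1,v_2)\rho_2(u_2,v_1)}{(\bar u_1-\bar u_2)(v_1-v_2)}\,.
\end{equation}
Their proof starts from the exact law of the Schur form of a Gaussian matrix. In this paper we show that \eqref{eq:CM}, \eqref{eq:rho4} and all their higher analogues hold for every matrix satisfying \eqref{H}.

\subsection{Motivation and earlier work}

Much is now known in the Gaussian case. Bourgade and Dubach \cite{BD} and Fyodorov \cite{F} found the law of the self-overlap $\Tr(Q_i^\dagger Q_i)$. The mean of the overlap $\Tr(Q_i^\dagger Q_j)$ is understood down to microscopic separations \cite{BD,ATTZ}. The two-point function of other Gaussian or invariant models has been computed with diagrams \cite{NT}, replicas \cite{CXR} and spherical transforms \cite{Bou}. Nowak and Tarnowski \cite{NT} expected it to be unchanged for the non-real eigenvalues of the real Ginibre ensemble, and the higher correlations of that ensemble are raised as a problem in \cite{CR}.

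For matrices with independent non-Gaussian entries, Osman \cite{O} proved that the law of the self-overlap is universal, and Dubova, Yang, Yau and Yin \cite{DYYY} proved that the components of eigenvectors are asymptotically Gaussian. Cipolloni, Erd\H os, Henheik and Schr\"oder \cite{CEHS} gave an optimal lower bound on self-overlaps. Closest to our subject, Cipolloni, Erd\H os and Xu \cite{CEX} proved optimal upper bounds on the decay of $\Tr(Q_i^\dagger Q_j)$ in $|\lambda_i-\lambda_j|$.

Results of this kind do not determine the correlation functions, and a rough count shows why. For well separated eigenvalues, a single trace $\Tr(Q_{i_1}^\dagger\cdots Q_{j_\ell})$ is typically of order one. According to \cite{CR}, its mean is only of order $N^{1-2\ell}$. The function $\rho_{2\ell}$ is thus what remains after a cancellation by many powers of $N$, which is invisible both to upper bounds and to convergence in distribution. Our task is to show that this cancellation survives a change of the entry law.

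\subsection{Notation and the main results}

Write $\tr=N^{-1}\Tr$ and $\Pi_\eps(v)=\sum_{i:|\lambda_i-v|<\eps}Q_i$. Fix a permutation $\sigma$ of $[\ell]=\{1,\dots,\ell\}$. For $\bu,\bv\in\D_1^\ell$, the quantity studied in \cite{CR} is
\begin{equation}\label{eq:def}
\widehat\rho_{N,\eps}(\sigma;\bu,\bv)=\eps^{-4\ell}\prod_{\mathcal L\in\sigma}\tr\prod_{\alpha\in\mathcal L}\Pi_\eps(u_\alpha)^\dagger\,\Pi_\eps(v_\alpha)\,,
\end{equation}
where $\mathcal L$ runs over the cycles of $\sigma$ and each inner product is ordered along its cycle.

Put $m=2\ell$ and $\bz=(z_1,\dots,z_m)=(\bu,\bv)$. Let $\CZ$ be the list $(z_1,\dots,z_m)$ if $\K=\C$, and the list $(z_1,\dots,z_m,\bar z_1,\dots,\bar z_m)$ if $\K=\R$. We denote by $\Dist(\bz)$ the least of the distances between two entries of $\CZ$ and between an entry of $\CZ$ and the unit circle.

For the complex Ginibre ensemble and $\Dist(\bu,\bv)>0$, set
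\[
\rho(\sigma;\bu,\bv)=\lim_{\eps\to0}\lim_{N\to\infty}\E[\widehat\rho_{N,\eps}(\sigma;\bu,\bv)]\,.
\]
Theorems 1.1 and 1.2 of \cite{CR} state that this limit exists, that it factorizes over the cycles of $\sigma$, and that it is a sum of products of $\rho_2$, indexed by non-crossing permutations, with coefficients rational in $\bar\bu$ and $\bv$. Throughout the paper $\rho$ denotes this Gaussian limit.

\begin{theorem}\label{T:1}
Let $M_N$ be real or complex matrices satisfying \eqref{H}. For every $\ell$, every permutation $\sigma$ of $[\ell]$ and all $\bu,\bv\in\D_1^\ell$ with $\Dist(\bu,\bv)>0$,
\[
\lim_{\eps\to0}\lim_{N\to\infty}\E[\widehat\rho_{N,\eps}(\sigma;\bu,\bv)]=\rho(\sigma;\bu,\bv)\,.
\]
In particular, the factorization and the formulas of \cite{CR} hold for $M_N$.
\end{theorem}

We deduce this from a quantitative statement in which no iterated limit is needed. Let $\rho_\eps(\sigma;\bu,\bv)$ be the average of $\rho(\sigma;\cdot)$ over the polydisc of radius $\eps$ centered at $(\bu,\bv)$.

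\begin{theorem}\label{T:2}
Assume \eqref{H}, and fix $\sigma$ and $b,\delta>0$. There is $c>0$ such that, for all large $N$,
\[
\big|\E[\widehat\rho_{N,\eps}(\sigma;\bu,\bv)]-\rho_\eps(\sigma;\bu,\bv)\big|\le N^{-1+\delta}
\]
whenever $\Dist(\bu,\bv)\ge N^{-c}$ and $N^{-b}\le\eps\le\frac14\Dist(\bu,\bv)$.
\end{theorem}

Since $b$ is arbitrary, the discs may be far smaller than the spacing between eigenvalues. Our last result shows that the boundedness of the density cannot be deleted from \eqref{H}.

\begin{proposition}\label{P:ex}
Let $u,v\in\D_1$ and $0<\eps<|u-v|/4$. There is a law on $\C$ with mean zero, variance one, finite moments of all orders and an unbounded density, for which the i.i.d.\ matrix satisfies $\E|\widehat\rho_{N,\eps}((1);u,v)|=\infty$ for every $N\ge3$.
\end{proposition}

\begin{remark*}
The exponent $c$ in Theorem \ref{T:2} is small. We expect $\rho$ to give the leading behavior in the bulk at all separations $\gg N^{-1/2}$, but we do not prove this. Nor do we determine how many moments are really needed.
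\end{remark*}

The proof has two parts. In Sections \ref{S:rec} and \ref{S:field} we treat matrices with a Gaussian component, by Schwinger--Dyson equations. Inside the spectrum the usual equations are of no direct use, because a derivative of a resolvent is not integrable. We therefore differentiate only along vector fields tangent to all the sets $\{\det(M-z_a)=0\}$. Such derivatives create no new resolvents, and the main point is that there are enough of them to remove the resolvents one by one. In Section \ref{S:comp} we pass to general entries by matching many moments and exchanging whole rows. Comparison with a Gaussian-divisible ensemble is a standard route to universality, see \cite{EY} and, in the non-Hermitian setting, \cite{MO,O}.

\section{From projections to resolvents}

From now on $N$ is large. Constants $c,C$ may change from line to line, and never depend on $N$, $\bz$ or the parameter $d\in(0,1/2]$ which defines the open set
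\[
\CU_d=\{\bz\in\D_1^m:\Dist(\bz)>d\}\,.
\]
An event holds \emph{with overwhelming probability} (w.o.p.) if its complement has probability $O(N^{-D})$ for every $D$.

\subsection{Contour integrals}

Let $R(z)=(M-z)^{-1}$ and
\[
F_N(\bz)=\prod_{\mathcal L\in\sigma}\tr\prod_{\alpha\in\mathcal L}R(u_\alpha)^\dagger R(v_\alpha)\,,\qquad
\CY=\prod_{a=1}^m\big(1+\|R(z_a)\|\big)\,.
\]
Almost surely no eigenvalue lies on a given circle. By Cauchy's formula, $\widehat\rho_{N,\eps}=\mathcal C_\eps F_N$, where
\[
\mathcal C_\eps f(\bu,\bv)=\eps^{-m}\int_{[0,2\pi]^m}f\big((u_\alpha+\eps e^{i\theta_\alpha})_\alpha,(v_\alpha+\eps e^{i\theta'_\alpha})_\alpha\big)\prod_{\alpha=1}^\ell e^{i(\theta'_\alpha-\theta_\alpha)}\frac{d\theta_\alpha\,d\theta_\alpha'}{4\pi^2}\,.
\]
For smooth $f$, Green's theorem identifies $\mathcal C_\eps f$ with the average of $\partial_{\bu}\partial_{\bar\bv}f$ over the polydisc. Our goal is therefore the following result.

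\begin{theorem}\label{T:F}
For the complex Ginibre ensemble, $\Phi=\lim_N\E F_N$ exists and is smooth where $\Dist>0$. Under \eqref{H}, for all $D,\delta>0$ there is $c>0$ such that, for $d\ge N^{-c}$,
\[
|\E F_N-\Phi-\mathcal E_{N,d}|\le N^{-D}\qquad\text{on }\CU_d\,.
\]
Here $\mathcal E_{N,d}$ is a smooth function on $\CU_d$ whose partial derivatives of order at most $m$ are bounded by $N^{-1+\delta}$.
\end{theorem}

\subsection{Two inputs}

The first input is a crude bound, whose proof is deferred to Appendix \ref{A:int}.

\begin{lemma}\label{L:int}
Assume \eqref{H} and $\Dist(\bz)\ge1/N$. Then $\E\CY^{3/2}\le N^C$, where $C$ depends only on $m$.
\end{lemma}

By H\"older's inequality, the complement of an event of overwhelming probability thus contributes $O(N^{-D})$, for every $D$, to the mean of any quantity bounded by $N^C\CY$. We call such contributions \emph{negligible}.

The second input is due to Alt, Erd\H os, Kr\"uger and Nemish. Let $X_1,X_2$ be independent matrices with independent entries which satisfy the first line of \eqref{H} after multiplication by $\sqrt N$. A \emph{pencil} of size $k$ is a matrix
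\[
\bP=a_0\otimes1+\sum_{j=1}^2(a_j\otimes X_j+b_j\otimes X_j^\dagger),\qquad a_j,b_j\in\C^{k\times k}.
\]
Let $\bP_{\rm free}$ be the same expression in two free circular elements of a $C^*$-algebra with faithful trace $\tau$, and let $g=(\id\otimes\tau)\bP_{\rm free}^{-1}$.

\begin{theorem}[{\cite[Theorem 4.7 and Lemma B.1(ii)]{AEKN}}]\label{T:K}
For all $k$ and $\delta>0$ there is $c=c(k,\delta)>0$ such that the following holds w.o.p. We have $\|X_j\|\le3$, and every pencil of size $k$ for which the coefficients and $\bP_{\rm free}^{-1}$ have norm at most $N^c$ satisfies
\[
\|\bP^{-1}\|\le2\|\bP_{\rm free}^{-1}\|,\quad
\max_{i\in[N]}\|(\bP^{-1})_{ii}-g\|\le N^{-\frac12+\delta},\quad
\|(\id\otimes\tr)\bP^{-1}-g\|\le N^{-1+\delta}.
\]
\end{theorem}

The cited results concern a Hermitian pencil with bounded coefficients. They place its eigenvalues within $N^{-c_0}$ of the self-consistent spectrum. At distance $s\in[N^{-c_0},1]$ from that set, they bound the entrywise and averaged errors of the resolvent by $s^{-C}N^{-1/2+o(1)}$ and $s^{-C}N^{-1+o(1)}$, with universal $c_0,C$. For constant variances the Dyson equation is solved by the free pencil, see \cite{HT}. The form above follows by applying this to the Hermitization of $N^{-c}\bP$ near the spectral parameter $0$, with a union bound over a net of coefficients of polynomial size.

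We also use one explicit case of the Dyson equation. If $x$ is circular, $y=x-z$ and $\eta>0$, then $\nu_\eta=\eta\,\tau((y^*y+\eta^2)^{-1})=\eta\,\tau((yy^*+\eta^2)^{-1})$ satisfies $(\eta+\nu_\eta)^2+|z|^2=1+\eta/\nu_\eta$. Hence $\nu_\eta\le1$ and $\eta+\nu_\eta\ge\sqrt{1-|z|^2}$. In particular,
\begin{equation}\label{eq:nu}
\nu_\eta\ge d/2\qquad\text{if }|z|\le1-d\text{ and }\eta\le d/2\,.
\end{equation}

\section{A recursive equation via tangent vector fields}\label{S:rec}

In this section $t\in(0,1)$ is fixed and
\begin{equation}\label{eq:div}
M=M_0+\sqrt t\,\Gamma\,.
\end{equation}
Here $\Gamma$ is a Ginibre matrix over $\K$, and $M_0/\sqrt{1-t}$ is an independent matrix over $\K$ as in Theorem \ref{T:K}. Then $M$ satisfies \eqref{H}. Constants may depend on $t$.

\subsection{Soft elements}

Let $L_1,\dots,L_4$ be the creation operators on the full Fock space over $\C^4$, so that $L_i^*L_j=\delta_{ij}$. Set
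\begin{equation}\label{eq:fock}
x=L_1+L_2^*,\qquad x'=L_3+L_4^*,\qquad x_0=(1-t)x+\sqrt{t(1-t)}\,x'.
\end{equation}
The vacuum state $\tau=\langle\Omega,\cdot\,\Omega\rangle$ is a faithful trace on the unital $C^*$-algebra $\CA$ generated by $x$ and $x_0$. The elements $x_0$ and $x-x_0$ are free and circular, with variances $1-t$ and $t$; see \cite{VDN}. Thus $(x,x_0)$ is the free model of $(M,M_0)$.

Let $\CO$ be the ring of families, indexed by $d$, of smooth functions on $\CU_d$ whose partial derivatives of each order $j\ge0$ are bounded by $d^{-C_j}$. Start from the non-commutative polynomials in the letters $x,x^*,x_0,x_0^*$ over $\CO$. Repeatedly adjoin the inverse of any element whose value in $\CA$ has an inverse of norm at most $d^{-C}$ throughout $\CU_d$. We denote the resulting algebra by $\CR$ and call its elements \emph{soft}.

The algebra $\CR$ is closed under differentiation in $\bz$, and $\tau(\CR)\subset\CO$. It is also closed under transposition, the linear map which reverses words and exchanges each letter with its adjoint. Indeed, this map preserves $\tau$ and therefore extends to an anti-automorphism of $\CA$. Voiculescu's free difference quotient $\db:\CR\to\CR\otimes_\CO\CR$ is the $\CO$-linear derivation such that
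\[
\db x^*=1\otimes1,\qquad\db x=\db x_0=\db x_0^*=0,\qquad \db B^{-1}=-B^{-1}(\db B)B^{-1},
\]
where $a(b\otimes b')a'=ab\otimes b'a'$. We write $\db B=\sum B'\otimes B''$.

Soft elements are evaluated on matrices by substituting $(M,M_0)$ for $(x,x_0)$, and we keep the same symbol for the result. An identity in $\CR$ involves finitely many inverses, and it remains true for matrices whenever these inverses exist. Put $\tr^\circ B=\tr B-\tau(B)$.

\begin{claim}\label{C:cut}
Fix $\delta>0$ and finitely many soft elements. There are $c,C>0$ and, for $d\ge N^{-c}$, a compactly supported $d^{-C}$-Lipschitz function $\Theta(M,M_0)\in[0,1]$, independent of $\bz$, with the following properties.
\begin{enumerate}
\item Near the support of $\Theta$, the given elements are defined and have norm at most $d^{-C}$ for all $\bz\in\CU_d$.
\item W.o.p., $\Theta=1$ near $(M,M_0)$, and $|\tr^\circ B|\le N^{-1+\delta}$ on $\CU_d$ for each of the given elements $B$.
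\end{enumerate}
\end{claim}

\begin{proof}
We use the usual linearization. Every soft element has the form $\alpha\bP^{-1}\beta$, where $\alpha,\beta$ are constant row and column vectors and $\bP$ is a pencil with coefficients in $\CO$ and $\|\bP_{\rm free}^{-1}\|\le d^{-C}$. For a letter or scalar $a$, a sum, a product and an inverse, take respectively
\[
\begin{pmatrix}1&-a\\0&1\end{pmatrix},\qquad
\begin{pmatrix}\bP_1&0\\0&\bP_2\end{pmatrix},\qquad
\begin{pmatrix}\bP_1&-\beta_1\alpha_2\\0&\bP_2\end{pmatrix},\qquad
\begin{pmatrix}\bP&\beta\\\alpha&0\end{pmatrix}.
\]
By Schur's formula, the representation is valid for matrices whenever the pencils of all subexpressions are invertible.

Let $s$ be the minimum of $(1+\|M\|+\|M_0\|)^{-1}$ and of the infimum over $\CU_d$ of the least singular values of these pencils. It is $d^{-C}$-Lipschitz, and Theorem \ref{T:K} gives $C_1$ such that $s\ge3d^{C_1}$ w.o.p. Take $\Theta=\vartheta(s/d^{C_1})$, where $\vartheta$ is a smooth nondecreasing function equal to $0$ on $[0,1]$ and to $1$ on $[2,\infty)$. The bound on $\tr^\circ B$ is the last estimate of Theorem \ref{T:K}.
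\end{proof}

\subsection{Key proposition}

Call a soft element $A$ \emph{tangent} if, for each entry $w$ of $\CZ$,
\[
A=(x^*-\bar w)A_w\qquad\text{for some soft }A_w\,.
\]
The next proposition, which we prove in Section \ref{S:field}, supplies the vector fields.

\begin{proposition}\label{P:key}
Let $z,w$ be different entries of $\CZ$, let $\iota\in\{0,1\}$, and let $B$ be soft. There are a tangent $A$ and a soft $B_0$ such that
\begin{equation}\label{eq:key}
B=(x_0-z)A+t(\tau\otimes\id)\db A-\iota\,t\,\tau(A_w)+(x-z)B_0\,.
\end{equation}
\end{proposition}

\subsection{The recursion}

A \emph{resolvent of color $a\in[m]$} is one of $R(z_a)$ and $R(z_a)^\dagger$. If $\K=\R$ we also allow their transposes, which are $R(\bar z_a)^\dagger$ and $R(\bar z_a)$. A \emph{hard trace} is an expression $\tr(S_1B_1\cdots S_rB_r)$ with $r\ge1$, resolvents $S_j$ and soft $B_j$. A \emph{monomial} is a product
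\[
T=f\,N^{-g}\,\tr^\circ A_1\cdots\tr^\circ A_k\cdot T_1\cdots T_q\,,
\]
where $f\in\CO$, $g\ge0$ is an integer, the $A_j$ are soft, and the $T_j$ are hard traces containing altogether $n$ resolvents, \emph{all of different colors}. The \emph{order} of $T$ is $g+k$, and its \emph{complexity} is $2n-q\in[0,2m]$. In particular, $F_N$ is a monomial of order zero.

\begin{proposition}\label{P:rec}
For every monomial $T$ with $n\ge1$ there are finitely many monomials $T'$, each having either larger order than $T$, or the same order and smaller complexity, such that
\[
\E[\Theta T]=\sum_{T'}\E[\Theta T']+\text{negligible terms},
\]
uniformly on $\CU_d$. Here $\Theta$ is given by Claim \ref{C:cut} for any sufficiently large finite set of soft elements. The expressions $T'$ do not depend on $N$ or on the law of $M_0$. For a given list $\CZ$, those of the same order as $T$ are given by the same formulas for $\K=\R$ and $\K=\C$.
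\end{proposition}

\begin{proof}
Write $T=\Psi\tr(WB)$, where $W=S_1B_1\cdots B_{r-1}S_r$. We assume that $S_r=R(z)$. The case $S_r=R(z)^\dagger$ is identical, with $M^\dagger$, $M_0^\dagger$ and the conjugate list in place of $M$, $M_0$ and $\CZ$.

If $S_1$ has the form $R(w)^\dagger$, put $\iota=1$. In this case $r\ge2$ and $w\ne z$, since the colors are different. Otherwise put $\iota=0$. Take $A$ and $B_0$ from Proposition \ref{P:key}. As $x_0-z=(x-z)-(x-x_0)$, we have
\begin{equation}\label{eq:start}
\begin{split}
\tr(WB)={}&\tr\big(W(M-z)(A+B_0)\big)-\tr\big(W(M-M_0)A\big)\\
&+t\sum\tau(A')\tr(WA'')-\iota\,t\,\tau(A_w)\tr W\,.
\end{split}
\end{equation}
In the first term $S_r$ cancels, so the complexity drops. (If $r=1$, the trace becomes soft and we split it as $\tau+\tr^\circ$.) We integrate the second term by parts.

Let $\nabla_{ij}$ be $\partial/\partial\bar M_{ij}$ if $\K=\C$ and $\partial/\partial M_{ij}$ if $\K=\R$, with $M_0$ fixed. In both cases $\E[(M-M_0)_{ij}f]=\frac tN\E[\nabla_{ij}f]$ for Lipschitz $f$. Consider the vector fields $V_{ik}=\sum_jA_{jk}\nabla_{ij}$, and let $e_{ij}$ be the matrix units. Then $V_{ik}M^\dagger=Ae_{ki}$ and $V_{ik}M=\mathbf 1_{\K=\R}\,e_{ik}A^{\mathsf T}$. Because $A$ is tangent, for every entry $p$ of $\CZ$,
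\begin{equation}\label{eq:tan}
V_{ik}R(p)^\dagger=-A_p\,e_{ki}\,R(p)^\dagger,\qquad
V_{ik}R(p)=-\mathbf 1_{\K=\R}\,R(p)\,e_{ik}\,A_{\bar p}^{\mathsf T}\,.
\end{equation}
Hence, if $U$ is any product of resolvents and soft elements, then $V_{ik}U$ is a finite sum of \emph{direct} terms $U'e_{ki}U''$ and, when $\K=\R$, \emph{twisted} terms $U'e_{ik}U''$. In each term, $U'$ and $U''$ together contain every resolvent of $U$ exactly once. We claim that
\begin{equation}\label{eq:ibp}
\E\big[\Theta\Psi\tr(W(M-M_0)A)\big]
=\frac t{N^2}\sum_{i,k}\E\Big[\Theta\Psi W_{ki}\sum_j\nabla_{ij}A_{jk}+V_{ik}(\Theta\Psi W_{ki})\Big].
\end{equation}
To see that the singularities contribute nothing, put $\Delta=\prod_{p\in\CZ}|\det(M-p)|^2$ and multiply $\Theta$ by $\vartheta(s\Delta)$. For this cutoff, \eqref{eq:ibp} is Gaussian integration by parts. By tangency, $V_{ik}\log\Delta$ is a sum of entries of the matrices $A_p$, so it is bounded on the support of $\Theta$. Thus $V_{ik}\vartheta(s\Delta)=s\Delta\,\vartheta'(s\Delta)V_{ik}\log\Delta$ is bounded there uniformly in $s$, and tends to zero almost surely as $s\to\infty$. By \eqref{eq:tan}, all integrands are dominated by a multiple of $\CY$. Lemma \ref{L:int} and dominated convergence give \eqref{eq:ibp}.

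We now list the terms on the right of \eqref{eq:ibp}, omitting the factors which are not differentiated.
\begin{enumerate}
\item The direct terms $A'e_{ji}A''$ of $\nabla_{ij}A$ give $t\sum\tr(A')\tr(WA'')$.
\item A direct term $W'e_{ki}W''$ of $V_{ik}W$ gives $t\tr W'\tr W''$. If the differentiated factor is $S_1$, this is $-\iota\,t\tr(A_w)\tr W$. The factor $S_r$ has no direct term. For every other factor, $W'$ contains $S_1$ and $W''$ contains $S_r$. One hard trace is then replaced by two, and the complexity drops.
\item A twisted term from $A$ gives $\frac tN\tr(W\tilde A)$ with $\tilde A$ soft. A twisted term $W'e_{ik}W''$ gives $\frac tN\tr(W'(W'')^{\mathsf T})$. In both cases the order increases by one.
\item When $V_{ik}$ acts on a trace $\tr U$ or $\tr^\circ U$ in $\Psi$, we obtain terms $\frac t{N^2}\tr(WU''U')$ and $\frac t{N^2}\tr(W(U''U')^{\mathsf T})$. The order increases by two if that trace was hard, and by one if it was soft.
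\item The terms containing $V_{ik}\Theta$ are negligible, by Claim \ref{C:cut}.
\end{enumerate}
Substitute this into \eqref{eq:start}. The terms in 1 and the term of $S_1$ in 2 combine with the second line of \eqref{eq:start} into
\[
-t\sum\tr^\circ(A')\tr(WA'')+\iota\,t\tr^\circ(A_w)\tr W\,,
\]
which again raises the order. Finally, the real and complex cases differ only by the twisted terms, all of which raise the order.
\end{proof}

\subsection{From the recursion to the expectation}

\begin{proposition}\label{P:div}
Theorem \ref{T:F} holds for matrices of the form \eqref{eq:div}.
\end{proposition}

\begin{proof}
We may assume $\delta<1$. Let $C_0$ be the exponent in Lemma \ref{L:int}, and fix an integer $D'\ge2(D+C_0+2)$. Starting from $F_N$, apply Proposition \ref{P:rec} to every monomial which contains a resolvent and has order less than $D'$. Along each branch the process stops after at most $(2m+1)D'$ steps, so it produces finitely many soft elements. Apply Claim \ref{C:cut}, with $\delta/2$, to these elements and their $\bz$-derivatives of order at most $m$. Then decrease $c$ so that the finitely many powers $d^{-C}$ which occur below are at most $N^{\delta/4}$.

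The difference $\E F_N-\E[\Theta F_N]$ is negligible, and there are three kinds of final monomials. Those of order at least $D'$ are bounded w.o.p.\ by $d^{-C}N^{-D'/2}\CY$, and contribute $O(N^{-D-1})$.

Let $\mathcal E_{N,d}$ be the sum of $\E[\Theta T]$ over the remaining monomials of positive order. These contain no resolvent, and have at least one factor $N^{-1}$ or $\tr^\circ$. Since $\Theta$ does not depend on $\bz$, and $\tr^\circ$ commutes with differentiation in $\bz$, Claim \ref{C:cut} gives the required bounds on $\mathcal E_{N,d}$.

The final monomials of order zero are elements of $\CO$. Their sum is a smooth function $\Phi_d$ on $\CU_d$ which depends neither on $N$ nor on the law of $M_0$. To identify it, note that a complex Ginibre matrix has the form \eqref{eq:div} for every $t$. Run the same recursion for this matrix, with the same $t$, the same list $\CZ$ and the same choices in Proposition \ref{P:key}. If $\CZ$ includes the conjugate points, the additional tangency does no harm. The monomials of order zero are unchanged. Letting $N\to\infty$ with $d$ fixed shows that the Ginibre limit $\Phi$ exists on $\CU_d$ and equals $\Phi_d$.
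\end{proof}

\section{Constructing the vector fields}\label{S:field}

This section proves Proposition \ref{P:key} and involves no random matrices. Put
\[
y=x-z,\qquad y_0=x_0-z,\qquad \CT(A)=y_0A+t(\tau\otimes\id)\db A\,.
\]

\subsection{Left and right null vectors}

We first show that approximate null vectors of $y$ and $y^*$ are almost orthogonal. This is a free counterpart of the bounds on overlaps of left and right singular vectors in \cite{CEHS}. Inner products are linear in the second variable.

\begin{claim}\label{C:orth}
Let $0<s\le1$, and let $f,g$ be vectors of norm at most one with $\|y^*f\|\le s$ and $\|yg\|\le s$. For every $k\ge0$,
\[
|\langle f,x^{*k}g\rangle|+|\langle f,x_0x^{*k}g\rangle|\le\frac{C_k\sqrt s}{1-|z|}\,.
\]
\end{claim}

\begin{proof}
By \eqref{eq:fock}, $L_2^*g=(z-L_1)g+O(s)$. Expanding the squares gives
\[
\|(z-L_1)g\|^2=\|(\bar z-L_1^*)g\|^2+\|g\|^2-\|L_1^*g\|^2 .
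\]
Since $L_1L_1^*+L_2L_2^*$ is an orthogonal projection, it follows that
\[
\|(\bar z-L_1^*)g\|^2+\|(1-L_1L_1^*-L_2L_2^*)g\|^2=O(s)\,.
\]
Write $\approx$ for equality up to $O(\sqrt s)$. We have shown that $L_1^*g\approx\bar zg$ and $g\approx L_1L_1^*g+L_2L_2^*g$, and in particular $L_4^*g\approx0$. The same argument for $x^*=L_2+L_1^*$ gives $L_2^*f\approx zf$ and $L_3^*f\approx0$. Therefore
\[
\langle f,g\rangle\approx\langle f,L_1L_1^*g\rangle+\langle L_2^*f,L_2^*g\rangle
\approx\bar z\,\langle f,(L_1+L_2^*)g\rangle\approx|z|^2\langle f,g\rangle\,,
\]
which bounds $\langle f,g\rangle$.

As $L_1^*L_2=0$, we have $x^{*k}g=\sum_{i+j=k}L_2^iL_1^{*j}g\approx\sum_{i+j=k}\bar z^jL_2^ig$. Hence $\langle f,x^{*k}g\rangle\approx(k+1)\bar z^k\langle f,g\rangle$ and $L_4^*x^{*k}g\approx0$. The latter, with $L_3^*f\approx0$, gives $\langle f,x'x^{*k}g\rangle\approx0$. Finally $\langle f,xx^{*k}g\rangle\approx z\langle f,x^{*k}g\rangle$, and $x_0$ is a linear combination of $x$ and $x'$.
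\end{proof}

\subsection{An exact solution}

\begin{lemma}\label{L:one}
There is $C$ with the following property. For every sufficiently large integer $j$, with $\eta=d^j$, there is a tangent $A$ such that $\CT(A)-1\in y\CR$ and
\begin{equation}\label{eq:small}
|\tau(AB)|+|\tau(A_wB)|\le d^{-C}\eta^{1/2}\|B\|\qquad\text{for all }B\in\CA\text{ and }w\in\CZ\setminus\{z\}.
\end{equation}
\end{lemma}

\begin{proof}
\emph{The ansatz.} Let $h=|\CZ|-1$ and
\[
\phi=\prod_{w\in\CZ\setminus\{z\}}\frac{x^*-\bar w}{\bar z-\bar w}\,.
\]
This is a polynomial in $y^*$ of degree $h$ with constant term $1$. Our unknown is a point $\omega=(\kappa,r)\in\C^{1+h}$, consisting of a number $\kappa$ and a polynomial $r$ in $y^*$ of degree less than $h$. Define
\begin{gather*}
E=y_0\phi+r,\qquad J=y+\kappa\eta E,\qquad G=Jy^*+\eta^2,\qquad\tilde G=y^*J+\eta^2,\\
H=\kappa\eta\,y^*G^{-1},\qquad A=\phi H\,.
\end{gather*}
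Suppose for now that $\omega$ has entries in $\CO$, and that $G^{-1}$ and $\tilde G^{-1}$ are soft. Then $A$ is tangent, since $\phi y^*$ is a scalar multiple of $\prod_{w\in\CZ}(x^*-\bar w)$. From $\db G=J\otimes1+\kappa\eta(\db E)y^*$ and $1-y^*G^{-1}J=\eta^2\tilde G^{-1}$ we obtain
\[
\db H=\kappa\eta^3\,\tilde G^{-1}\otimes G^{-1}-H(\db E)H,\qquad
\db A=(\db\phi-A\,\db E)H+\kappa\eta^3\,\phi\tilde G^{-1}\otimes G^{-1}.
\]
Assume that $\omega$ solves
\begin{equation}\label{eq:fix}
\kappa=\frac1{t\eta\,\tau(\phi\tilde G^{-1})}\,,\qquad r=t(\tau\otimes\id)(\db\phi-A\,\db E)\,.
\end{equation}
Then, as required,
\[
\CT(A)=y_0\phi H+rH+\eta^2G^{-1}=(\kappa\eta Ey^*+\eta^2)G^{-1}=1-yy^*G^{-1}.
\]
The right side of the second equation in \eqref{eq:fix} is a polynomial in $y^*$ of degree less than $h$. So \eqref{eq:fix} is a fixed point equation $\omega=\mathcal M(\omega)$ in $\C^{1+h}$.

\emph{Estimates.} Let $\omega_0=\big(1/(t\nu_\eta),\,t(\tau\otimes\id)\db\phi\big)$ and $|\omega-\omega_0|\le1$. In this part of the proof $C$ does not depend on $j$. By \eqref{eq:nu}, $|\omega|\le d^{-C}$. Thus $E$ is a linear combination of the elements $x^{*k}$ and $x_0x^{*k}$, $k\le h$, with coefficients bounded by $d^{-C}$. The element $U=\eta y^*(yy^*+\eta^2)^{-1}$ satisfies
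\[
\|U\|\le1,\qquad\|yU\|\le\eta,\qquad\|Uy\|\le\eta,\qquad\tau(U^*U)\le\eta\nu_\eta\le\eta\,.
\]
Claim \ref{C:orth} therefore gives $\|UEU\|\le d^{-C}\eta^{1/2}$. For large $j$, the squares of $\kappa EU$ and $\kappa UE$ have norm at most $1/2$. Hence $1+\kappa EU$ and $1+\kappa UE$ have inverses of norm at most $d^{-C}$. Since
\[
G=(1+\kappa EU)(yy^*+\eta^2),\qquad\tilde G=(y^*y+\eta^2)(1+\kappa UE),
\]
the inverses of $G$ and $\tilde G$ exist and have norm at most $d^{-C}\eta^{-2}$. Moreover $H=\kappa U(1+\kappa EU)^{-1}$, so $\tau(H^*H)\le d^{-C}\eta$. Both $A$ and $A_w$, $w\ne z$, are products of a polynomial and $H$, and \eqref{eq:small} follows from the Cauchy--Schwarz inequality. In particular, the second component of $\mathcal M(\omega)-\omega_0$ is $O(d^{-C}\eta^{1/2})$.

For the first component, let $g$ be the unit vector proportional to $(y^*y+\eta^2)^{-1/2}\Omega$. Since $\tau$ is a trace,
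\[
\eta\,\tau(\phi\tilde G^{-1})=\nu_\eta\,\langle\phi^*g,(1+\kappa UE)^{-1}g\rangle\,.
\]
We have $\|yg\|^2\le\eta/\nu_\eta$. Hence $\|\phi^*g-g\|\le d^{-C}\eta^{1/2}$, and $\|UEg\|\le d^{-C}\eta^{1/4}$ by Claim \ref{C:orth}. The inner product is therefore $1+O(d^{-C}\eta^{1/4})$. Altogether, if $j$ is large, then
\[
|\mathcal M(\omega)-\omega_0|\le d^{-C}\eta^{1/4}\le1/5\qquad\text{for }|\omega-\omega_0|\le1 .
\]

\emph{The fixed point.} Fix such a $j$. The map $\mathcal M$ is holomorphic in $\omega$. By Cauchy's estimate, its derivative has norm at most $2/5$ on the ball $|\omega-\omega_0|\le1/2$. It has a unique fixed point in this ball, at distance at most $1/5$ from $\omega_0$. The implicit function theorem shows that the fixed point is a smooth function of $\bz\in\CU_d$. Every partial derivative of $\mathcal M$ in $(\omega,\bz)$ is bounded by a power of $1/d$. Differentiating $\omega=\mathcal M(\omega)$, we see that the same holds for the fixed point. So its entries lie in $\CO$, and $G^{-1}$, $\tilde G^{-1}$ are soft.
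\end{proof}

\subsection{Proof of Proposition \ref{P:key}}

Every soft $B$ belongs to a finite list $B_1=1,B_2,\dots,B_n$ of soft elements such that
\[
\db B_i=\sum_kC_{ik}\otimes B_k\qquad\text{with }C_{ik}\in\CR\,.
\]
This is clear for letters and scalars. Suppose that $(B_i)$ and $(\tilde B_i)$ are such lists for $B$ and $\tilde B$. For $B+\tilde B$ take their union together with $B+\tilde B$. For $B\tilde B$ take the elements $B_i\tilde B$ and $\tilde B_i$. For $B^{-1}$ take $1$ and the elements $B_iB^{-1}$.

Fix such a list, and let $A$ be given by Lemma \ref{L:one}. Each $AB_i$ is tangent, with $(AB_i)_w=A_wB_i$. By the Leibniz rule, $\CT(AB_i)=\CT(A)B_i+t\sum_k\tau(AC_{ik})B_k$. Thus, modulo $y\CR$,
\[
\CT(AB_i)-\iota\,t\,\tau((AB_i)_w)\equiv B_i+\sum_k\mathsf K_{ik}B_k,\qquad
\mathsf K_{ik}=t\,\tau(AC_{ik})-\iota\,t\,\tau(A_wB_i)\delta_{k1}\,.
\]
The list does not depend on the integer $j$ of Lemma \ref{L:one}. By \eqref{eq:small}, we may choose $j$ so large that $\|\mathsf K\|\le1/2$. Then $(1+\mathsf K)^{-1}$ has entries in $\CO$. If $B=B_p$, the tangent element $\sum_i((1+\mathsf K)^{-1})_{pi}AB_i$ solves \eqref{eq:key}.\qed

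\section{Removing the Gaussian component}\label{S:comp}

\subsection{Matching moments}

Moments of a complex random variable mean the joint moments of its real and imaginary parts.

\begin{lemma}\label{L:match}
For every $K\ge2$ there are $t\in(0,1)$ and a finite set $\Sigma\subset\K$ with the following property. Each law satisfying \eqref{H} has the same moments up to order $K$ as some $\chi_0+\sqrt t\,\gamma$, where $\chi_0$ takes values in $\Sigma$ and $\gamma$ is an independent standard Gaussian in $\K$.
\end{lemma}

\begin{proof}
Let $\mathcal H$ be the convex hull of the vectors of moments of orders $1,\dots,K$ of all point masses. The moment vectors of the laws satisfying \eqref{H} form a compact set. This set lies in the interior of $\mathcal H$. Otherwise a separating hyperplane would give a nonconstant polynomial $P\ge0$ with $\E P(\chi)=0$, which is impossible when $\chi$ has a density. By compactness, the set lies in the interior of the polytope spanned by the point masses at some finite set $\Sigma$. Adding $\sqrt t\,\gamma$ acts on moment vectors by an affine map which tends to the identity as $t\to0$. For small $t$, the preimage of our compact set is therefore contained in the polytope.
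\end{proof}

\begin{proposition}\label{P:comp}
For every $D$ there are $K$ and $c>0$, depending only on $D$ and $m$, with the following property. Let $M$ and $\tilde M$ satisfy \eqref{H} over the same field, and suppose that corresponding entries have equal moments up to order $K$. Then, for $\Dist(\bz)\ge N^{-c}$,
\[
|\E F_N(M)-\E F_N(\tilde M)|\le N^{-D}.
\]
\end{proposition}

As $F_N$ is singular, we do not expand it in single entries. Its singularities depend on a given row only through $m$ linear forms, and we compare the densities of these forms. For this their coefficients must be spread out.

\begin{claim}\label{C:deloc}
There is a universal $\beta\in(0,1)$ such that, for $|z|\le1-N^{-\beta}$ and $i\in[N]$, the vector $n=R(z)e_i/\|R(z)e_i\|$ satisfies w.o.p.
\[
\|(M-z)n\|\le N^{-\beta},\qquad\|n\|_\infty\le N^{-\beta}.
\]
\end{claim}

\begin{proof}
Let $Y=M-z$, and apply Theorem \ref{T:K} to $\left(\begin{smallmatrix}-\mathrm i\eta&Y\\Y^\dagger&-\mathrm i\eta\end{smallmatrix}\right)$. There is a universal $c_0\in(0,1/4)$ such that, w.o.p.\ and for $N^{-c_0}\le\eta\le1$, the diagonal entries of $\eta(YY^\dagger+\eta^2)^{-1}$ and $\eta(Y^\dagger Y+\eta^2)^{-1}$ are within $N^{-1/4}$ of $\nu_\eta$. Put $\beta=c_0/9$. For $\eta=N^{-c_0}$, \eqref{eq:nu} gives
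\[
\|Yn\|^{-2}=\|R(z)e_i\|^2\ge\big((YY^\dagger+\eta^2)^{-1}\big)_{ii}\ge N^{c_0/2}.
\]
For $\eta=N^{-c_0/4}$, the Cauchy--Schwarz inequality then gives
\[
|n(j)|^2\le\langle n,(Y^\dagger Y+\eta^2)n\rangle\,\big((Y^\dagger Y+\eta^2)^{-1}\big)_{jj}\le4\eta\le N^{-2\beta}.\qedhere
\]
\end{proof}

We also need the independence of approximate eigenvectors.

\begin{claim}\label{C:ind}
For every $k$ there is $C_k$ with the following property. Let $\|M\|\le T$ with $T\ge1$, and let $w_1,\dots,w_k\in\D_1$ have mutual distances at least $d$. If $n_1,\dots,n_k$ are unit vectors with $\|(M-w_j)n_j\|\le(d/T)^{C_k}$, then the least singular value of the matrix $(n_1,\dots,n_k)$ is at least $(d/T)^{C_k}$.
\end{claim}

\begin{proof}
Let $q_j$ be the Lagrange polynomials of the $w_j$. These polynomials and their divided differences at the $w_i$, evaluated at $M$, have norm at most $(T/d)^C$. So $\|q_j(M)n_i-\delta_{ij}n_i\|\le1/(2k)$ if $C_k$ is large. Given coefficients $\alpha_i$, choose $j$ with $|\alpha_j|$ maximal. Then $(T/d)^C\|\sum_i\alpha_in_i\|\ge\|q_j(M)\sum_i\alpha_in_i\|\ge|\alpha_j|/2$.
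\end{proof}

\subsection{Proof of Proposition \ref{P:comp}}

In this proof, exponents $C$ depend only on $m$. We exchange one row at a time; all intermediate matrices satisfy \eqref{H}. Let $M$ now denote one of them, and let $M^\xi$ be $M$ with its $i$-th row replaced by $N^{-1/2}\xi^{\mathsf T}$, where $\xi$ is independent of $M$. It suffices to show that the two values of $\E F_N(M^\xi)$, for the two laws of $\xi$, differ by at most $N^{-D-1}$.

Put $R_a=R(z_a)$, $n_a=R_ae_i/\|R_ae_i\|$ and $h=N^{-1/2}\xi-M^{\mathsf T}e_i$. The Sherman--Morrison formula reads
\begin{equation}\label{eq:SM}
(M^\xi-z_a)^{-1}=R_a-\frac{n_ah^{\mathsf T}R_a}{\zeta_a}\,,\qquad\zeta_a=\|R_ae_i\|^{-1}+h^{\mathsf T}n_a\,.
\end{equation}
By Lemma \ref{L:int} for $M^\xi$, we may restrict, at negligible cost, to the following two events. The first concerns only $M$: we require that $\|M\|\le3$ and that each $n_a$ satisfies the bounds of Claim \ref{C:deloc}. The second is that $Z=(\xi^{\mathsf T}n_a)_{a\le m}\in\C^m$ satisfies $\|Z\|_\infty\le N$.

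Fix $M$ in the first event. Let $\mathbf n$ be the matrix whose columns are the $n_a$, together with the $\bar n_a$ if $\K=\R$. It has $k=|\CZ|$ columns. By Claim \ref{C:ind}, its least singular value is at least $N^{-\beta/4}$ if $c$ is small.

By \eqref{eq:SM}, $F_N(M^\xi)$ is a sum of at most $N^C$ terms $\alpha\,q(\xi)\psi(Z)$. Here $|\alpha|\le C\CY(M)$, the factor $q$ is a monomial in $\xi,\bar\xi$ of degree at most $m$, and $\psi$ is a product of factors $1/\zeta_a$ or $1/\bar\zeta_a$ with distinct indices $a$. Since $\zeta_a-N^{-1/2}Z_a$ is constant, the integral of $|\psi|$ over $\{\|Z\|_\infty\le N\}$ is at most $N^C$. We will show that the measures $\E[q(\xi);Z\in\cdot\,]$ for the two laws have densities which differ by at most $N^{C-\beta K/2}$ everywhere. The total difference is then at most $N^{C-\beta K/2}\,\E\CY$, and a large $K$ completes the proof.

The Fourier transform of such a measure is
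\[
\E\big[q(\xi)e^{\mathrm i\re\sum_a\omega_aZ_a}\big]=\prod_{j=1}^N\E\big[q_j(\xi_j)e^{\mathrm i\re(\xi_jw_j)}\big],\qquad\omega\in\C^m,
\]
where $q=\prod_jq_j(\xi_j)$, and $w=\sum_a\omega_an_a$ if $\K=\C$, while $w=\re\sum_a\omega_an_a$ if $\K=\R$. We have $\|w\|_\infty\le CN^{-\beta}|\omega|$. Also $q_j=1$ outside a set $J_0$ of at most $m$ indices. We bound the $L^1$ distance between the two transforms.

If $|\omega|\le N^{\beta/2}$, then $|w_j|\le CN^{-\beta/2}$. By Taylor's formula, corresponding factors for the two laws differ by $O(N^{-\beta(K-m)/2})$. The factors outside $J_0$ have modulus at most one, and the others are bounded. So this region contributes at most $N^{C-\beta K/2}$.

For $|\omega|>N^{\beta/2}$ we treat each law separately. The function $\varphi_j(w)=\E e^{\mathrm i\re(\xi_jw)}$ satisfies
\begin{equation}\label{eq:char}
\int_\K|\varphi_j|^2=O(1),\qquad|\varphi_j(w)|\le\exp\big(-c_1\min(|w|^2,1)\big)
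\end{equation}
for some $c_1>0$. The first bound is Plancherel's identity. For the second, note that $\BP(|\xi_j|\le2)\ge3/4$. For any $\theta$ and $s\in(0,1)$, the points $p\in\K$ with $|p|\le2$ for which $\re(pw)-\theta$ is within $s\min(|w|,1)$ of $2\pi\mathbb Z$ form a set of measure $O(s)$. Taking $s$ small in terms of $\mu_0$ gives $\E[1-\cos(\re(\xi_jw)-\theta)]\ge c_1\min(|w|^2,1)$, as needed.

Deleting a bounded number of rows changes the least singular value of $\mathbf n$ by $O(N^{-\beta})$. By the Cauchy--Binet formula, there are therefore two sets $J_1,J_2$ of $k$ rows, disjoint from each other and from $J_0$, whose minors have modulus at least $N^{-C}$. For $s=1,2$, the linear map $\omega\mapsto(w_j)_{j\in J_s}$ from $\C^m$ to $\K^k$ then has Jacobian at least $N^{-C}$. By \eqref{eq:char} and the Cauchy--Schwarz inequality,
\[
\int_{\C^m}\prod_{j\in J_1\cup J_2}|\varphi_j(w_j)|\,d\omega\le N^C.
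\]
For the remaining indices,
\[
\sum_{j\notin J_0\cup J_1\cup J_2}\min(|w_j|^2,1)\ge\frac{c_2N^{-\beta/2}|\omega|^2}{\max(1,\|w\|_\infty^2)}\ge c_3N^{\beta/2}.
\]
Hence the region $|\omega|>N^{\beta/2}$ contributes at most $N^C\exp(-c_1c_3N^{\beta/2})$. Fourier inversion gives the required bound on the densities.\qed

\subsection{Proof of the main theorems}

\begin{proof}[Proof of Theorem \ref{T:F}]
Take $K\ge2$ from Proposition \ref{P:comp}, with $D+1$ in place of $D$. Lemma \ref{L:match} provides a matrix $\tilde M$ of the form \eqref{eq:div}, with $t$ independent of $N$, whose entries match those of $M$ up to order $K$. Apply Proposition \ref{P:div} to $\tilde M$, again with $D+1$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{T:1} and \ref{T:2}]
Apply Theorem \ref{T:F} with $D=mb+1$, with $\delta/2$ in place of $\delta$, and with $d=\Dist(\bu,\bv)/3$. This value of $d$ is allowed if $c$ is half of the exponent given there. The closed polydisc of radius $\eps$ lies in $\CU_d$. By Lemma \ref{L:int} and Fubini's theorem,
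\[
\E[\widehat\rho_{N,\eps}]=\mathcal C_\eps\E F_N=\mathcal C_\eps\Phi+\mathcal C_\eps\mathcal E_{N,d}+O(\eps^{-m}N^{-D})=\mathcal C_\eps\Phi+O(N^{-1+\delta/2}).
\]
Here we used that $\mathcal C_\eps\mathcal E_{N,d}$ is an average of derivatives of order $m$. For the complex Ginibre ensemble, letting $N\to\infty$ and then $\eps\to0$ shows that $\rho=\partial_\bu\partial_{\bar\bv}\Phi$. Hence $\mathcal C_\eps\Phi=\rho_\eps$, which proves Theorem \ref{T:2}. Theorem \ref{T:1} follows since $\rho$ is continuous.
\end{proof}

\begin{proof}[Proof of Proposition \ref{P:ex}]
For small $s>0$ put $\lambda_1=u+\eps-s$ and $\lambda_2=u+\eps+s$. Consider the $N\times N$ matrix
\[
\begin{pmatrix}\lambda_1&1&0\\0&\lambda_2&1\\0&0&v\end{pmatrix}\oplus\Lambda\,,
\]
where $\Lambda$ is diagonal with distinct entries in $[2,3]$. Then $\Pi_\eps(u)=Q_1$ and $\Pi_\eps(v)=Q_3$. Since $\mathbf r_1=e_1$ and $\mathbf l_3=e_3^{\mathsf T}$,
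\[
|\Tr Q_1^\dagger Q_3|=|\mathbf r_3(1)|\,|\mathbf l_1(3)|=\frac1{2s\,|v-\lambda_1|^2\,|v-\lambda_2|}\longrightarrow\infty\qquad\text{as }s\to0 .
\]
Let $p_{N,k}=\alpha N^{-2}2^{-N-k}$, with $\alpha>0$ small. By continuity, for each $N\ge3$ and $k\ge1$ there are $N^2$ discs $\D_{ij}^{N,k}\subset\{|z|\le4\sqrt N\}$ such that $|\widehat\rho_{N,\eps}|\ge k\,p_{N,k}^{-N^2}$ whenever $\chi_{ij}\in\D_{ij}^{N,k}$ for all $i,j$. Spread mass $p_{N,k}$ uniformly over each of these discs. The resulting measure has finite moments, and its mass and second moment are $O(\alpha)$. Adding a suitable multiple of a Gaussian law, we obtain a probability law with mean zero and variance one. Under this law $\E|\widehat\rho_{N,\eps}|\ge k$ for every $k$. We may take the discs so small that the density is unbounded.
\end{proof}

\appendix

\section{Proof of Lemma \ref{L:int}}\label{A:int}

Exponents in this appendix depend only on $m$. Write $R_a=R(z_a)$. The main step is the joint tail bound
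\begin{equation}\label{eq:tail}
\BP\big(\|M\|\le T,\ 1+\|R_a\|\ge s_a\text{ for all }a\big)\le T^C\prod_{a=1}^ms_a^{-2},\qquad T\ge N,\ s_a\ge1 .
\end{equation}
For a single resolvent, much sharper bounds of this type are known; see \cite{EJ} and the references there. Let $C_1$ be large. At the cost of a power of $T$, we may discard the indices with $s_a<T^{C_1}$. So we assume that $s_a\ge T^{C_1}$ for all $a$.

Let $M$ belong to the event in \eqref{eq:tail}. Choose a set $I\subset[N]$ of size $m$ which contains the index of a longest column of each $R_a$. For $p\in[m^2]$, let $\theta_p$ be the vector supported on $I$ with entries $1,p,\dots,p^{m-1}$. Any $m$ of these vectors form a basis of $\C^I$. Hence, for a small $c=c(m)$ and each $a$, at most $m-1$ of them satisfy $\|R_a\theta_p\|<cN^{-1/2}\|R_a\|$. Some $\theta=\theta_p$ therefore satisfies
\begin{equation}\label{eq:theta}
\|R_a\theta\|\ge s_a/T\qquad\text{for all }a\,.
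\end{equation}
The unit vectors $n_a=R_a\theta/\|R_a\theta\|$ obey $\|(M-z_a)n_a\|\le CT^{1-C_1}$. Let $\mathbf n$ be the matrix with columns $n_a$, together with $\bar n_a$ if $\K=\R$. By Claim \ref{C:ind} and the Cauchy--Binet formula, there is a set $J$ of $|\CZ|$ rows such that
\begin{equation}\label{eq:minor}
|\det\mathbf n_J|\ge T^{-C}.
\end{equation}

There are at most $N^C$ triples $(I,\theta,J)$. Fix one, and let $\mathcal B$ be the set of matrices of norm at most $T$ which satisfy \eqref{eq:theta} and \eqref{eq:minor}. Condition on the entries outside the block $I\times J$. The block has density at most $N^C$, and on $\mathcal B$ it lies in a ball of radius $CT$. Foliate the space of blocks by the affine subspaces $\{M+\theta\xi^{\mathsf T}:\xi\in\K^J\}$. If such a subspace meets $\mathcal B$, choose its base point $M$ in $\mathcal B$. By the Sherman--Morrison formula,
\[
\|(M+\theta\xi^{\mathsf T}-z_a)^{-1}\theta\|^{-1}=\big|\,\|R_a\theta\|^{-1}+\xi^{\mathsf T}n_a\big|\,.
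\]
Thus $M+\theta\xi^{\mathsf T}\in\mathcal B$ forces each $\xi^{\mathsf T}n_a$ into a fixed disc of radius $T/s_a$. By \eqref{eq:minor}, the map $\xi\mapsto(\xi^{\mathsf T}n_a)_a$ from $\K^J$ to $\C^m$ has Jacobian at least $T^{-C}$. The set of such $\xi$ therefore has measure at most $T^C\prod_as_a^{-2}$. Fubini's theorem and a union bound give \eqref{eq:tail}.

Summing \eqref{eq:tail} over dyadic values of the $s_a$, we get $\E[\CY^{7/4};\|M\|\le T]\le T^C$. For $T\ge N$, the moment bounds in \eqref{H} and the Hilbert--Schmidt norm give $\BP(\|M\|>T)=O(T^{-p})$ for every $p$. By H\"older's inequality,
\[
\E\CY^{3/2}\le N^C+\sum_{j\ge0}(2^{j+1}N)^C\,\BP(\|M\|>2^jN)^{1/7}\le N^C+1\,.\qquad\qed
\]

\begin{thebibliography}{DYYY24}

\bibitem[AEKN19]{AEKN} J.~Alt, L.~Erd\H os, T.~Kr\"uger and Y.~Nemish. Location of the spectrum of Kronecker random matrices. \emph{Ann. Inst. H. Poincar\'e Probab. Statist.}, 55, 2019. arXiv:1706.08343.

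\bibitem[ATTZ19]{ATTZ} G.~Akemann, R.~Tribe, A.~Tsareas and O.~Zaboronski. On the determinantal structure of conditional overlaps for the complex Ginibre ensemble. arXiv:1903.09016.

\bibitem[BD18]{BD} P.~Bourgade and G.~Dubach. The distribution of overlaps between eigenvectors of Ginibre matrices. arXiv:1801.01219.

\bibitem[Bou26]{Bou} P.~Bousseyroux. A rank-two spherical transform for eigenvector and singular-vector overlaps. arXiv:2609.22334.

\bibitem[CEHS24]{CEHS} G.~Cipolloni, L.~Erd\H os, J.~Henheik and D.~Schr\"oder. Optimal lower bound on eigenvector overlaps for non-Hermitian random matrices. \emph{J. Funct. Anal.}, 287:110495, 2024.

\bibitem[CEX26]{CEX} G.~Cipolloni, L.~Erd\H os and Y.~Xu. Optimal decay of eigenvector overlap for non-Hermitian random matrices. \emph{J. Funct. Anal.}, 290:111180, 2026.

\bibitem[CM98]{CM} J.~T. Chalker and B.~Mehlig. Eigenvector statistics in non-Hermitian random matrix ensembles. \emph{Phys. Rev. Lett.}, 81:3367--3370, 1998.

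\bibitem[CR18]{CR} N.~Crawford and R.~Rosenthal. Eigenvector correlations in the complex Ginibre ensemble. arXiv:1805.08993.

\bibitem[CXR26]{CXR} Z.~Chen, Z.~Xiao and S.~Ryu. Universal eigenvector statistics of non-Hermitian random matrices. arXiv:2609.22079.

\bibitem[DYYY24]{DYYY} S.~Dubova, K.~Yang, H.-T. Yau and J.~Yin. Gaussian statistics for left and right eigenvectors of complex non-Hermitian matrices. arXiv:2403.19644.

\bibitem[EJ24]{EJ} L.~Erd\H os and H.~C. Ji. Wegner estimate and upper bound on the eigenvalue condition number of non-Hermitian random matrices. \emph{Comm. Pure Appl. Math.}, 77, 2024.

\bibitem[EY17]{EY} L.~Erd\H os and H.-T. Yau. \emph{A dynamical approach to random matrix theory}. Courant Lecture Notes 28, AMS, 2017.

\bibitem[Fyo17]{F} Y.~V. Fyodorov. On statistics of bi-orthogonal eigenvectors in real and complex Ginibre ensembles: combining partial Schur decomposition with supersymmetry. arXiv:1710.04699.

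\bibitem[HT05]{HT} U.~Haagerup and S.~Thorbj\o rnsen. A new application of random matrices: $\mathrm{Ext}(C^*_{\rm red}(F_2))$ is not a group. \emph{Ann. of Math.}, 162:711--775, 2005.

\bibitem[MO24]{MO} A.~Maltsev and M.~Osman. Bulk universality for complex non-Hermitian matrices with independent and identically distributed entries. \emph{Probab. Theory Related Fields}, 2024.

\bibitem[NT18]{NT} M.~A. Nowak and W.~Tarnowski. Probing non-orthogonality of eigenvectors in non-Hermitian matrix models: diagrammatic approach. arXiv:1801.02526.

\bibitem[Osm24]{O} M.~Osman. Universality for diagonal eigenvector overlaps of non-Hermitian random matrices. arXiv:2409.16144.

\bibitem[VDN92]{VDN} D.~Voiculescu, K.~Dykema and A.~Nica. \emph{Free random variables}. CRM Monograph Series 1, AMS, 1992.

\end{thebibliography}
\end{document}
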